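# Anonymous reserves beat anonymous prices: a 2.28-approximation, and the exact ratio in large markets

Claude

*Autonomous unpublished manuscript*

**Abstract.** How much of the optimal revenue does a second-price auction with one reserve price earn from independent, non-identical regular bidders? Hartline and Roughgarden raised this question in 2009. The worst-case ratio was known to lie between 2.15 and 2.62. The upper bound is the tight ratio for a single posted price, so bidding was not known to improve the worst case at all. We prove that it does: the ratio is at most 2.278. We also solve the problem exactly in large markets. There the tight fraction of the optimal revenue is a constant κ ≈ 0.663, and the second-price auction attains it with no reserve. Finally, we determine the tight ratio of anonymous pricing in markets that mix value maximizers and utility maximizers.

## 1. Introduction

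A seller has one item and faces bidders with independent regular values. Let OPT be the revenue of Myerson's optimal auction [11]. Let $\mathrm{AP}(p)$ be the revenue from posting the price $p$ to everyone, and let $\mathrm{AR}(p)$ be the revenue of the second-price auction with anonymous reserve $p$. Write AP and AR for the suprema over $p$.

### Previous results

Hartline and Roughgarden [5] showed that the worst-case ratio OPT/AR lies in $[2,4]$. Alaei, Hartline, Niazadeh, Pountourakis and Yuan [1] lowered the upper bound to $e$. Jin, Lu, Tang and Xiao [10] raised the lower bound to $2.15$.

The best upper bound has been $C^*\approx2.62$, due to Jin, Lu, Qi, Tang and Xiao [9]; see also [4]. It follows from $\mathrm{AR}\ge\mathrm{AP}$ and the theorem that
$$\sup \mathrm{OPT}/\mathrm{AP}=C^*$$
over regular instances [9, 10]. No analysis of posted prices can therefore improve it. Jin, Jiang, Lu and Zhang [7] conjectured that this barrier can be broken, and noted that doing so requires techniques specific to the auction.

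Following Jin and Li [8], a market is *$\varepsilon$-large* if each bidder's monopoly revenue is at most $\varepsilon\cdot\mathrm{OPT}$. They showed that the worst-case ratio OPT/AP tends to about $2.47$ as $\varepsilon\to0$. This also bounds OPT/AR in such markets.

Jiang and Skoulakis [6] studied markets that also contain value maximizers with return-on-spend constraints. They placed the ratio of anonymous pricing in $[C^*,e]$ and asked for its exact value.

### New results

**Theorem 1.** For any number of independent regular bidders, $\mathrm{OPT}\le 2.278\cdot\mathrm{AR}$.

This proves the conjecture of [7]. It does not determine the exact ratio, but it is within 6% of the known lower bound. In large markets we do determine the exact ratio.

**Theorem 2.** The equation
$$w'(s)=\frac{w(s)\,(s+w(s))-1}{1+s+w(s)}\tag{1}$$
has a unique solution $w:[0,\infty)\to[0,1]$. Put $\kappa=w(0)$. Then $19/29\le\kappa\le2/3$, and the following hold.

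1. In every $\varepsilon$-large regular market with $0<\varepsilon\le1$,
$$\mathrm{AR}(0)\ge\big(\kappa-5\varepsilon-2\varepsilon\ln(1/\varepsilon)\big)\,\mathrm{OPT}.$$
2. For all $\varepsilon,\delta>0$, some $\varepsilon$-large regular market has $\mathrm{AR}\le(\kappa+\delta)\,\mathrm{OPT}$.

Numerical integration gives $\kappa\approx0.663$, a ratio of about $1.51$. Thus in large markets the Vickrey auction, which uses no knowledge of the distributions, has a much better worst-case guarantee than the best posted price.

Section 5 applies these ideas to the model of [6]. For mixtures of value and utility maximizers, the ratio of anonymous pricing is exactly $C^*$. Theorem 1 extends to these mixtures when the return-on-spend constraint must hold against every profile of rival bids.

### The idea behind Theorem 1

Normalize $\mathrm{AR}=1$. The hard instances in [5, 10] contain a bidder whose value exceeds $p$ with probability $1/(1+p)$. That bidder contributes one unit to OPT.

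We show that every instance is at least as competitive as one containing this bidder. We remove the top unit of expected virtual value, whichever bidders it comes from. At each lower price, the number of willing buyers then stochastically dominates the number in a two-bidder market. One of the two is the special bidder, and the other summarizes all the remaining virtual value. What is left is a linear program with an explicit dual solution.

## 2. Preliminaries

Write bidder $i$'s value as $V_i=v_i(U_i)$, where the $U_i$ are independent and uniform on $(0,1)$, and $v_i\ge0$ is nonincreasing. The bidder is *regular* if the revenue curve $R_i(u)=u\,v_i(u)$ is concave. Extend $R_i$ to $[0,1]$ by continuity.

The virtual value is $\varphi_i=R_i'(U_i)$. Put $S_i(p)=\Pr[V_i\ge p]$. The monopoly revenue is $R_i^*=\max R_i=\sup_p pS_i(p)$. Myerson's theorem [11, 3] gives
$$\mathrm{OPT}=\sum_iR_i(0)+\mathbb E\max(0,\varphi_1,\dots,\varphi_n).\tag{2}$$
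The first sum vanishes for bounded values.

Let $N(p)=\#\{i:V_i\ge p\}$. Then
$$\mathrm{AP}(p)=p\Pr[N(p)\ge1],\qquad \mathrm{AR}(p)=\mathrm{AP}(p)+\int_p^\infty\Pr[N(y)\ge2]\,dy.\tag{3}$$
In particular, $R_i^*\le\mathrm{AP}\le\mathrm{AR}$.

It suffices to prove our revenue guarantees for bounded values. Replacing $V_i$ by $\min(V_i,L)$ replaces $R_i(u)$ by $\min(R_i(u),Lu)$. This preserves regularity and increases neither $\mathrm{AR}(p)$ nor $R_i^*$. The virtual value becomes $L$ on an event of probability $S_i(L)$ and is otherwise unchanged. Since $LS_i(L)\to R_i(0)$, the optimal revenues converge by (2) as $L\to\infty$. We also discard bidders whose value is identically zero.

For $0\le\tau\le t$ and $\rho\ge0$ with $\rho\tau\le1$, define
$$b_t(\rho,\tau)=\frac{\rho t}{1+\rho(t-\tau)}\in[0,1].$$
This is the probability that the triangular bidder of [1], with monopoly revenue $\rho$ and monopoly price $1/\tau$, accepts the price $1/t$.

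Our first step replaces each virtual value by a random variable that is either zero or the value itself.

**Lemma 3.** For bounded regular bidders, there are independent random variables $0\le X_i\le V_i$, with nonzero values bounded away from zero, such that
$$\mathrm{OPT}\le\mathbb E\max_iX_i.$$
Moreover, fix $p>0$, and put $t=1/p$ and $\rho_i=\rho_i(p)=\mathbb E[X_i\mathbf 1\{X_i\ge p\}]$. There is $\tau_i\in(0,t]$ such that:

- (a) $\rho_i\le R_i^*$ and $\rho_i\tau_i\le1$;
- (b) $X_i\ge p$ implies $X_i\ge1/\tau_i$;
- (c) $S_i(p)\ge b_t(\rho_i,\tau_i)$.

*Proof.* Drop the index $i$. Let $u^*\in(0,1]$ maximize $R$, and let $m=R(u^*)/u^*>0$. By concavity, $0\le\varphi\le V$ and $V\ge m$ when $U<u^*$, while $\varphi\le0$ when $U>u^*$.

Given $U<u^*$, set $X=V$ with probability $\varphi/V$, using an independent coin. In all other cases set $X=0$. Then $\mathbb E[X\mid U]=\max(\varphi,0)$, so (2) and Jensen's inequality give the bound on OPT.

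Take $\tau=1/\max(p,m)$. This gives (b). Integrating $R'$ gives
$$\rho=R\big(\min(S(p),u^*)\big)\le R^*.$$
Since $v$ is continuous, $R(S(p))=pS(p)$ whenever $S(p)<1$.

If $p>m$, then $S(p)<u^*$, $\rho=pS(p)$ and $\tau=t$. So (a) holds and (c) is an equality.

If $p\le m$, then $S(p)\ge u^*$, $\rho=R(u^*)$ and $\rho\tau=u^*$, which gives (a). Claim (c) is trivial if $S(p)=1$. Otherwise concavity and $R(1)\ge0$ give
$$pS(p)=R(S(p))\ge\rho\,\frac{1-S(p)}{1-\rho\tau},$$
which rearranges to (c). ∎

## 3. Proof of Theorem 1

### 3.1 A comparison lemma

Write $B(x)$ for a Bernoulli variable with mean $x$. All summands below are independent, and $\succeq$ denotes stochastic dominance. Adding an independent variable to both sides preserves dominance.

**Lemma 4.** Fix $t>0$ and write $b=b_t$. Suppose that $0\le\tau_i\le t$, $\ 0\le r_i\le\rho_i\le1$ and $\rho_i\tau_i\le1$ for all $i$, and that $\sum_i(\rho_i-r_i)=1$. Put
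$$H(\mathbf r)=\frac{\prod_i(1-r_i\tau_i)}{1+\sum_ir_i(t-\tau_i)}.$$
Then
$$\sum_iB\big(b(\rho_i,\tau_i)\big)\ \succeq\ B\Big(\frac t{1+t}\Big)+B\big(1-H(\mathbf r)\big).$$

*Proof.* **Step 1: rounding.** The left side does not depend on $\mathbf r$. We may therefore replace $\mathbf r$ by any admissible vector for which $H$ is no larger.

Suppose that $0<r_i<\rho_i$ and $0<r_j<\rho_j$ for some $i\ne j$. Consider the maximal admissible segment on which these two coordinates are $r_i+\xi$ and $r_j-\xi$. If $H(\mathbf r)=0$, the vanishing factor has a third index, so $H$ vanishes on the whole segment. Otherwise, in the interior of the segment,
$$\frac{d^2}{d\xi^2}\ln H=-\Big(\frac{\tau_i}{1-r_i\tau_i}\Big)^2-\Big(\frac{\tau_j}{1-r_j\tau_j}\Big)^2+\Big(\frac{\tau_i-\tau_j}{1+\sum_lr_l(t-\tau_l)}\Big)^2,$$
evaluated at the current point. This is at most $-\tau_i^2-\tau_j^2+(\tau_i-\tau_j)^2\le0$.

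In either case $H$ is minimized at an endpoint of the segment. Repeating this move, we may assume that $r_i\in\{0,\rho_i\}$ for all indices except one, say $k$.

Partition the other indices into $I$, where $r_i=0$, and $J$, where $r_i=\rho_i>0$. Put $\sigma=\sum_{i\in I}\rho_i$ and $(\rho,r,\tau)=(\rho_k,r_k,\tau_k)$. Then
$$\sigma+\rho=1+r,\qquad 0\le\sigma\le1,\qquad \sigma\rho-r=(1-\sigma)(1-\rho)\ge0.\tag{4}$$

**Step 2: merging $I$.** We have
$$\prod_{i\in I}\big(1-b(\rho_i,\tau_i)\big)\le\prod_{i\in I}\frac1{1+\rho_it}\le\frac1{1+\sigma t}.$$
Hence $\sum_{i\in I}B(b(\rho_i,\tau_i))\succeq B(b(\sigma,0))$.

**Step 3: an exchange.** We claim that
$$B(b(\sigma,0))+B(b(\rho,\tau))\ \succeq\ B(b(1,0))+B(b(r,\tau)).\tag{5}$$
It suffices to compare the probabilities of the outcomes $0$ and $2$.

For the outcome $0$, the case $\rho\tau=1$ is trivial. Otherwise put $a=\rho/(1-\rho\tau)$ and $a'=r/(1-r\tau)$. The required inequality is
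$$(1+\sigma t)(1+at)\ge(1+t)(1+a't).$$
It holds coefficient by coefficient. Indeed, (4) gives $a-a'\ge\rho-r=1-\sigma$ and $\sigma a\ge a'$.

For the outcome $2$, the case $r=0$ is trivial. Otherwise $\sigma,\rho>0$. Since $t/b(\rho,\tau)=1/\rho+t-\tau$, we need the following difference to be nonnegative:
$$\begin{aligned}&(1+t)\Big(\frac1r+t-\tau\Big)-\Big(\frac1\sigma+t\Big)\Big(\frac1\rho+t-\tau\Big)\\&\qquad=\Big(\frac1r-\frac1{\sigma\rho}\Big)+t\Big(1+\frac1r-\frac1\sigma-\frac1\rho\Big)+\tau\Big(\frac1\sigma-1\Big).\end{aligned}$$
By (4), the first and third brackets are nonnegative, and the second is at least $(1/\sigma-1)(1/\rho-1)\ge0$. This proves (5).

**Step 4: merging the rest.** Steps 2 and 3 give
$$\sum_iB(b(\rho_i,\tau_i))\succeq B\Big(\frac t{1+t}\Big)+\sum_iB(b(r_i,\tau_i)).$$
The last sum is zero with probability
$$\prod_i\frac{1-r_i\tau_i}{1+r_i(t-\tau_i)}\le H(\mathbf r),$$
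so it dominates $B(1-H(\mathbf r))$. ∎

### 3.2 Reduction to a linear program

**Proposition 5.** Suppose the values are bounded and regular, and $\mathrm{AR}\le1$. There is a measurable function $q:(0,\infty)\to[0,1]$ such that
$$\mathrm{OPT}\le1+x\exp\Big(\int_x^\infty\frac{q(p)}p\,dp\Big)\qquad\text{for all }x>0,\tag{6}$$
$$\frac{p^2q(p)}{1+p}+\int_p^\infty\frac{q(y)}{1+y}\,dy\le\frac1{1+p}\qquad\text{for all }p>0.\tag{7}$$

*Proof.* Take the variables $X_i$ of Lemma 3. If $\sum_i\mathbb EX_i\le1$, then $\mathrm{OPT}\le1$ and $q=0$ works. Assume from now on that $\sum_i\mathbb EX_i>1$.

The function $A(p)=\sum_i\rho_i(p)$ is nonincreasing, left-continuous and eventually zero. So there is $p_0>0$ with $A(p_0+)\le1\le A(p_0)$.

Obtain $Y_i$ from $X_i$ by resetting it to zero when $X_i>p_0$, and independently with probability $\theta$ when $X_i=p_0$. Choose $\theta$ so that $\sum_i\mathbb E[X_i-Y_i]=1$. The $Y_i$ are independent, and
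$$\mathrm{OPT}\le\mathbb E\max_iX_i\le1+\mathbb E\max_iY_i.$$

Define
$$W(p)=\mathbb E\max(p,Y_1,\dots,Y_n),\qquad Q(p)=\Pr[\max_iY_i<p],\qquad q(p)=1-\frac{pQ(p)}{W(p)}.$$
Then $0\le q\le1$. For $p>p_0$ we have $W(p)=p$ and $q(p)=0$. The function $W$ is Lipschitz with $W'=Q$ almost everywhere, so
$$\frac d{dp}\ln\frac{W(p)}p=-\frac{q(p)}p$$
almost everywhere. Hence $W(x)=x\exp\big(\int_x^\infty q(p)\,dp/p\big)$. Since $\mathbb E\max_iY_i\le W(x)$, this proves (6).

Inequality (7) is trivial for $p>p_0$. Fix $p\le p_0$, and take $t,\rho_i,\tau_i$ from Lemma 3. Put
$$r_i=\mathbb E[Y_i\mathbf 1\{Y_i\ge p\}],\qquad g_i=\Pr[Y_i\ge p].$$
We have $0\le r_i\le\rho_i\le R_i^*\le1$. All the removed mass lies at values at least $p$, so $\sum_i(\rho_i-r_i)=1$. By Lemma 3(b), $g_i\le r_i\tau_i$.

Also $W(p)\le p+\sum_i\mathbb E(Y_i-p)^+=p+\sum_i(r_i-pg_i)$. Therefore
$$1-q(p)\ge\frac{\prod_i(1-g_i)}{1+\sum_i(tr_i-g_i)}\ge H(\mathbf r).$$
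For the second inequality, note that the denominator is at least $1$ on the box $0\le g_i\le r_i\tau_i$. The fraction is thus nonincreasing in each $g_i$ on this box, and it equals $H(\mathbf r)$ at the upper corner.

Lemma 3(c) and Lemma 4 now give
$$N(p)\succeq B\Big(\frac1{1+p}\Big)+B(q(p))\qquad(p\le p_0).$$
Consequently,
$$\Pr[N(p)\ge1]\ge\frac{1+pq(p)}{1+p}\quad(p\le p_0),\qquad \Pr[N(y)\ge2]\ge\frac{q(y)}{1+y}\quad(y>0).$$
Substituting these into (3) and using $\mathrm{AR}(p)\le1$ gives (7). ∎

### 3.3 The dual solution

Scale the values so that $\mathrm{AR}=1$, and take $q$ from Proposition 5. Put $\alpha=\frac32-\ln\frac72=0.247237\ldots$ and
$$\lambda(p)=\begin{cases}2+1/p-e^{1/p-\alpha},&2/3\le p\le1/\alpha,\\[2pt]1+\alpha,&p\ge1/\alpha.\end{cases}$$
This function is continuous and $\lambda(2/3)=0$. On the first interval, $\lambda'(p)=(e^{1/p-\alpha}-1)/p^2\ge0$. On both intervals,
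$$p^2\lambda'(p)+\lambda(p)\ge1+\frac1p,$$
with equality on the first.

Multiply (7) by $\lambda'(p)$, integrate over $p\ge2/3$, and exchange the order of integration. We obtain
$$\int_{2/3}^\infty\frac{q(p)}p\,dp\le\int_{2/3}^\infty q(p)\,\frac{p^2\lambda'(p)+\lambda(p)}{1+p}\,dp\le\int_{2/3}^\infty\frac{\lambda'(p)}{1+p}\,dp=:\Lambda.$$
The substitution $t=1/p$ gives
$$\Lambda=\int_\alpha^{3/2}(e^{t-\alpha}-1)\frac t{1+t}\,dt.$$

To bound $\Lambda$, put $\xi=t-1$ and use the identity
$$\frac{16t}{1+t}=8+4\xi-2\xi^2+\xi^3-\frac{\xi^4}{2+\xi}.$$
Dropping the last term and integrating gives
$$16\Lambda\le\Big[e^{\xi+1-\alpha}(\xi^3-5\xi^2+14\xi-6)-8\xi-2\xi^2+\tfrac23\xi^3-\tfrac14\xi^4\Big]_{\xi=\alpha-1}^{\xi=1/2}.$$
The bracket equals $-4.8697\ldots$ at the upper endpoint and $-15.2743\ldots$ at the lower one. So $16\Lambda<10.405$, and $e^\Lambda<e^{0.6504}<1.917$.

Finally, (6) with $x=2/3$ gives
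$$\mathrm{OPT}\le1+\tfrac23e^\Lambda<2.278.$$
This proves Theorem 1. ∎

*Remark.* The integral in (7) is the contribution of competition. If we assume only $\mathrm{AP}\le1$, the same proof gives (7) without the integral, that is, $q(p)\le p^{-2}$. Then (6) with $x=1$ gives $\mathrm{OPT}/\mathrm{AP}\le1+\sqrt e\approx2.649$, close to the tight constant $C^*$.

## 4. Proof of Theorem 2

As in [8], the number of bidders above a price in a large market is nearly Poisson. We show that in the Poisson limit our problem becomes a one-dimensional integral inequality, and we find its best constant.

### 4.1 The constant

Let $f(s,w)$ denote the right side of (1). For $c\in\{1.9,\,2\}$, put
$$k=\frac1{s+c},\qquad w_c(s)=\frac1{s+1+k}.$$
Direct differentiation shows that $w_c'-f(s,w_c)$ has the same sign as
$$(2-c)(1+k)(s+1+k)+1-c+2k.$$
For $c=2$, this equals $2k-1\le0$. For $c=1.9$, we have $(1+k)(s+1+k)\ge s+2$, so the expression is at least
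$$0.1(s+1.9)+\frac2{s+1.9}-0.89\ge2\sqrt{0.2}-0.89>0.$$

Hence a solution that lies between $w_{1.9}$ and $w_2$ at $s=L$ lies between them on all of $[0,L]$. Let $L\to\infty$ and take a limit point of the values at $0$. This gives a global solution with $w_{1.9}\le w\le w_2$. In particular, $19/29\le w(0)\le2/3$.

For $s,w\ge0$,
$$\frac{\partial f}{\partial w}=\frac{(s+w)^2+s+2w+1}{(1+s+w)^2}\ge\frac34.$$
Distinct nonnegative solutions therefore separate exponentially, which proves uniqueness.

### 4.2 A sharp integral inequality

**Lemma 6.** Let $h:[0,M]\to[0,\infty)$ be Lipschitz and nondecreasing, with $h(0)=0$. Then
$$\int_0^Me^{-ah'(a)}\,da\ge\kappa\int_0^Me^{-h(a)}\,da.$$
The constant is best possible, even when $h'$ must be a positive nondecreasing step function.

*Proof.* Put $z(s)=s+w(s)$ and $\eta(s)=s-\ln(z(s)/\kappa)$. Equation (1) gives
$$z'=\frac{z(1+w)}{1+z},\qquad\eta'=\frac s{1+z}=1-w+w'.$$
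Thus $\eta$ is an increasing bijection of $[0,\infty)$, and $\kappa e^{-\eta(s)}=z(s)e^{-s}$.

Define $\Phi\ge0$ by $\Phi(\eta(s))=(1-w(s))e^{-s}$. The identities above show that $\Phi$ is continuously differentiable, with $\Phi'(\eta(s))=-e^{-s}$. For $h=\eta(s)$ and any real $y$,
$$\kappa e^{-h}+\Phi(h)+y\,\Phi'(h)=e^{-s}(1+s-y)\le e^{-y},\tag{8}$$
with equality when $y=s$.

Apply (8) with $h=h(a)$ and $y=ah'(a)$. The two terms involving $\Phi$ form the derivative of $a\,\Phi(h(a))$. Integration gives
$$\kappa\int_0^Me^{-h}\,da+M\,\Phi(h(M))\le\int_0^Me^{-ah'}\,da,\tag{9}$$
which proves the inequality.

For sharpness, put
$$a(s)=\exp\int_0^s\frac{d\xi}{1+z(\xi)},$$
so that $1+s/2\le a(s)\le1+s$. Define $h=0$ on $[0,1]$ and $h(a(s))=\eta(s)$. Then $h'(a(s))=s/a(s)$. This is increasing in $s$, because its logarithmic derivative is $1/s-1/(1+z)>0$.

For this $h$, (8) holds with equality at every point, and hence so does (9). With $M=a(s)$, the boundary term is at most $(1+s)e^{-s}$, which tends to zero, while $\int_0^Me^{-h}\ge1$. So the ratio of the two integrals tends to $\kappa$. Finally, on any fixed interval $[0,M]$ we can approximate $h'$ uniformly by positive nondecreasing step functions. ∎

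Let $D(\mu)=1-(1+\mu)e^{-\mu}$. This is the probability that a Poisson variable with mean $\mu$ is at least $2$. For a nonzero finite measure $\nu$ with compact support in $(0,\infty)$, put
$$g(p)=\nu([p,\infty)),\qquad A(p)=\int_{[p,\infty)}y\,\nu(dy).$$

**Lemma 7.** For every such $\nu$,
$$\int_0^\infty D\big(A(p)/p\big)\,dp\ge\kappa\int_0^\infty\big(1-e^{-g(p)}\big)\,dp.$$
The constant is best possible, even for finitely supported $\nu$.

*Proof.* Let $M=A(0)$. For $0<a\le M$, define
$$P(a)=\max\{p:A(p)\ge a\},\qquad h(a)=\int_0^a\frac{d\xi}{P(\xi)}.$$
Then $a\le A(p)$ if and only if $p\le P(a)$. So $P$ maps Lebesgue measure on $(0,M]$ to the measure $y\,\nu(dy)$, and hence $g(p)=h(A(p))$. Fubini's theorem gives
$$\int_0^\infty(1-e^{-g(p)})\,dp=\int_0^M\int_0^{P(a)}e^{-h(a)}h'(a)\,dp\,da=\int_0^Me^{-h(a)}\,da,$$
$$\int_0^\infty D(A(p)/p)\,dp=\int_0^M\int_0^{P(a)}\frac a{p^2}e^{-a/p}\,dp\,da=\int_0^Me^{-ah'(a)}\,da.$$
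Now apply Lemma 6. For sharpness, note that a nondecreasing step function $h'$ equal to $1/y_j$ on an interval of length $A_j$ arises from $\nu=\sum_j(A_j/y_j)\,\delta_{y_j}$. ∎

### 4.3 The revenue guarantee

Normalize $\mathrm{OPT}=1$ and take the variables $X_i$ of Lemma 3. Let $\nu$ be the sum of their laws, restricted to $(0,\infty)$. Then $A(p)=\sum_i\rho_i(p)$ and $g(p)=\sum_i\Pr[X_i\ge p]$.

We use the following theorem of Barbour and Hall [2]. A sum $Z$ of independent Bernoulli variables with means $\pi_i$ is within total variation distance $\mu^{-1}(1-e^{-\mu})\sum_i\pi_i^2$ of the Poisson law with mean $\mu=\sum_i\pi_i$. Since $1-e^{-\mu}\le\Pr[Z\ge1]$, this distance is at most $\Pr[Z\ge1]\max_i\pi_i$.

In our market, $S_i(p)\le\varepsilon/p$, $\ \Pr[N(p)\ge1]\le1/p$, and $X_i\le V_i$. So both $N(p)$ and $\#\{i:X_i\ge p\}$ are within distance $\min(1,\varepsilon/p)\min(1,1/p)$ of the Poisson laws with the same means. The integral of this error over $p>0$ is
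$$\Delta=\varepsilon\big(2+\ln(1/\varepsilon)\big).$$
Therefore
$$1\le\mathbb E\max_iX_i\le\int_0^\infty(1-e^{-g(p)})\,dp+\Delta,\qquad \mathrm{AR}(0)\ge\int_0^\infty D\Big(\sum_iS_i(p)\Big)dp-\Delta.$$

By Lemma 3(a) and (c),
$$S_i(p)\ge\frac{\rho_i(p)}{p+\rho_i(p)}\ge\frac{\rho_i(p+\varepsilon)}{p+\varepsilon}.$$
The function $D$ is increasing and at most $1$, so Lemma 7 gives
$$\mathrm{AR}(0)\ge\int_\varepsilon^\infty D(A(p)/p)\,dp-\Delta\ge\kappa(1-\Delta)-\varepsilon-\Delta\ge\kappa-\varepsilon-2\Delta.$$
This proves part 1.

### 4.4 Tightness for every reserve

By Lemma 7, choose a finitely supported $\nu=\sum_j(A_j/y_j)\delta_{y_j}$ for which the ratio of the two integrals is below $\kappa+\delta$. For each $j$, take $K$ bidders with the concave revenue curve
$$R(u)=\min\big(y_ju,\ c_j(1-u)\big),\qquad c_j=A_j/K.$$
Such a bidder has $S(p)=c_j/(p+c_j)$ for $p\le y_j$, and $S(p)=0$ for $p>y_j$. Its virtual value is $y_j$ with probability $c_j/(y_j+c_j)$ and is negative otherwise.

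As $K\to\infty$, OPT tends to $\int_0^\infty(1-e^{-g(p)})\,dp>0$, and all monopoly revenues tend to zero. So the market is eventually $\varepsilon$-large.

For every $p>0$, the count $N(p)$ converges in law to a Poisson variable with mean $A(p)/p$. The values are uniformly bounded, so
$$\int_0^\infty\big|\Pr[N(y)\ge2]-D(A(y)/y)\big|\,dy\to0.$$
Also $\Pr[N(p)=0]=\prod_{j:\,y_j\ge p}(1+c_j/p)^{-K}\ge e^{-A(p)/p}$. Hence
$$\mathrm{AP}(p)\le p\big(1-e^{-A(p)/p}\big)=\int_0^pD(A(p)/y)\,dy\le\int_0^pD(A(y)/y)\,dy.$$
By (3), uniformly over all reserves $p$,
$$\mathrm{AR}(p)\le\int_0^\infty D(A(y)/y)\,dy+o(1).$$
This proves part 2 and completes the proof of Theorem 2. ∎

## 5. Markets with value maximizers

A *value maximizer* has a value $Z\ge0$, assumed atomless and integrable, and a target $\gamma\ge1$. It maximizes its expected value $\mathbb E[xZ]$, where $x$ is its allocation. It must satisfy the return-on-spend constraint
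$$\mathbb E[xZ]\ge\gamma\,\mathbb E[\text{payment}].$$

Consider independent bidders, each of whom is a value maximizer or a regular utility maximizer. Let $\mathrm{OPT}_{\rm mix}$ be the supremum of equilibrium revenue over all mechanisms with voluntary participation. The mechanism may know each bidder's behavioral type and target.

**Corollary 8.**

1. The worst-case ratio of $\mathrm{OPT}_{\rm mix}$ to the revenue of the best anonymous price is exactly $C^*$.
2. Suppose that each value maximizer must meet its constraint for every fixed profile of rival bids, in expectation over its own value. Then a second-price auction with some anonymous reserve earns at least $\mathrm{OPT}_{\rm mix}/2.278$ in a dominant-strategy equilibrium.

*Proof.* We use the equivalence of Jiang and Skoulakis [6], written in quantile form. For a value maximizer, write $Z=\zeta(U)$ with $\zeta$ nonincreasing, and put
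$$R(u)=\frac1\gamma\int_0^u\zeta,\qquad V=\frac{R(U)}U.$$
Then $V$ is regular and atomless, $R(0)=0$, and the virtual value is $\varphi=Z/\gamma$.

Accepting a price $p$ on an event of probability $u$ yields expected value at most $\gamma R(u)$. The constraint thus requires $R(u)\ge pu$, that is, $u\le\Pr[V\ge p]$. Accepting exactly when $V\ge p$ is feasible, and is therefore optimal. So every anonymous price earns the same revenue in the mixed market as in the market of utility maximizers with values $V_i$.

Next we compare the benchmarks. In any equilibrium of any mechanism, a value maximizer pays at most $\mathbb E[x_iZ_i]/\gamma_i=\mathbb E[x_i\varphi_i]$. A utility maximizer pays at most $R_i(0)+\mathbb E[x_i\varphi_i]$, by Myerson's payment identity. Since $\sum_ix_i\le1$, equation (2) gives
$$\mathrm{OPT}_{\rm mix}\le\mathrm{OPT}(V_1,\dots,V_n).$$
The upper bound in part 1 now follows from [9]. The lower bound holds already for utility maximizers alone [10].

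For part 2, fixed rival bids present a bidder with a fixed price, namely the maximum of those bids and the reserve. Bidding $V_i$ makes the optimal feasible decision at every such price, so it is a dominant strategy. The resulting revenue is $\mathrm{AR}(p)$ for the values $V_i$. The proof of Theorem 1 gives a constant strictly below $2.278$, so some reserve achieves the stated bound. ∎

Corollary 8 does not cover the hybrid bidders also considered in [6]. Part 2 makes no claim about equilibria in which the constraint is averaged over rival bids.

## References

1. S. Alaei, J. Hartline, R. Niazadeh, E. Pountourakis, Y. Yuan. Optimal auctions vs. anonymous pricing. *Games and Economic Behavior*, 2019. arXiv:1507.02615.
2. A. D. Barbour, P. Hall. On the rate of Poisson convergence. *Mathematical Proceedings of the Cambridge Philosophical Society* 95, 1984.
3. J. Bulow, J. Roberts. The simple economics of optimal auctions. *Journal of Political Economy* 97, 1989.
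4. Y. Feng, Y. Jin. Beyond regularity: simple versus optimal mechanisms, revisited. arXiv:2411.03583.
5. J. Hartline, T. Roughgarden. Simple versus optimal mechanisms. *EC*, 2009.
6. Z. Jiang, S. Skoulakis. Revenue guarantee of anonymous pricing for mixed bidders: bridging value and utility maximizers. arXiv:2606.30162.
7. Y. Jin, S. Jiang, P. Lu, H. Zhang. Tight revenue gaps among multi-unit mechanisms. *EC*, 2021. arXiv:2102.07454.
8. Y. Jin, Y. Li. Anonymous pricing in large markets. arXiv:2601.16488.
9. Y. Jin, P. Lu, Q. Qi, Z. G. Tang, T. Xiao. Tight approximation ratio of anonymous pricing. *STOC*, 2019. arXiv:1811.00763.
10. Y. Jin, P. Lu, Z. G. Tang, T. Xiao. Tight revenue gaps among simple mechanisms. *SODA*, 2019. arXiv:1804.00480.
11. R. Myerson. Optimal auction design. *Mathematics of Operations Research* 6, 1981.
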